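\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{mydef}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\w}{\mathbf w}
\newcommand{\M}{\mathbf M}
\newcommand{\Art}{\operatorname{Art}}
\newcommand{\Log}{\operatorname{Log}}

\title{Non-vanishing and independence of quadratic $L$-functions over $\FF_q(T)$}
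\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix an odd prime power $q$. We prove that for 100\% of $k$-tuples of hyperelliptic curves over $\FF_q$, no choice of one Frobenius eigenvalue from each curve satisfies a prescribed multiplicative relation, even up to roots of unity. Consequently 100\% of products of $k$ hyperelliptic curves satisfy the Tate conjecture over $\overline{\FF}_q$, and 100\% of pairs of quadratic $L$-functions have no common zero on the critical line. The case $k=1$ gives a uniform version of the non-vanishing conjecture stated by Koymans, Pagano and Shusterman.
\end{abstract}

\section{Introduction}
Chowla \cite{Cho} conjectured that quadratic Dirichlet $L$-functions do not vanish at $\frac12$. Over $\FF_q(T)$ there are infinitely many exceptions, as Li \cite{Li} showed. One still expects a zero at a prescribed point to be rare. Koymans, Pagano and Shusterman \cite{KPS} state this as follows.

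\begin{conjecture}\label{conj}
Let $q$ be an odd prime power and let $\operatorname{Re}(s)=\frac12$. Among the squarefree $D\in\FF_q[T]$ of degree $n$, the proportion with $L(s,\chi_D)\ne0$ tends to $1$ as $n\to\infty$.
\end{conjecture}

They prove it for $s=\frac12$, $q\equiv1\bmod8$ and $n$ odd. Shen \cite{Shen} removed the conditions on $q$ and $n$, still for $s=\frac12$.

Behind the conjecture lies a stronger expectation: the zeros of a typical $L$-function should be unrelated to any given number, and to the zeros of other typical $L$-functions. Geometric applications require this stronger form. Cycles on a product of curves are governed by relations between zeros of different $L$-functions, and over $\overline{\FF}_q$ such relations matter up to arbitrary roots of unity.

Let $\mathcal H_n$ be the set of monic squarefree polynomials of degree $n$ in $\FF_q[T]$, with the uniform probability measure. Write $C_D$ for the smooth projective curve $y^2=D(T)$, write $J_D$ for its Jacobian, and write $\cE(D)$ for its set of Frobenius eigenvalues.

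\begin{theorem}\label{tMain}
Let $q$ be an odd prime power and let $k\ge1$. There are $C,c>0$, depending only on $q$ and $k$, with the following property. Let $m_1,\dots,m_k$ be non-zero integers, let $\beta\in\mathbb C^\times$, and choose $D_i\in\mathcal H_{n_i}$ independently. Then
\[
\PP\Big(\alpha_1^{m_1}\cdots\alpha_k^{m_k}/\beta\text{ is a root of unity for some }\alpha_i\in\cE(D_i)\Big)\le\frac{C}{(\max_i n_i)^{c}}.
\]
\end{theorem}

In the corollaries, all constants depend only on $q$ and, where it occurs, $k$.

\begin{corollary}\label{cAn}
\textup{(a)} Let $\operatorname{Re}(s)=\frac12$. Outside a proportion $O(n^{-c})$, the squarefree $D$ of degree $n$ satisfy
\[
L\Big(s+\frac{2\pi i\theta}{\log q},\chi_D\Big)\ne0\qquad\text{for all }\theta\in\Q.
\]
In particular Conjecture \ref{conj} holds, uniformly in $s$.

\textup{(b)} Outside a proportion $O(n^{-c})$ of pairs of squarefree $D_1,D_2$ of degree $n$, the functions $L(s,\chi_{D_1})$ and $L(s,\chi_{D_2})$ have no common zero on the critical line.
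\end{corollary}

\begin{corollary}\label{cGeom}
Choose $D\in\mathcal H_n$ and $D_i\in\mathcal H_{n_i}$ independently, where $n_i\ge n$. Each of the following holds with probability $1-O(n^{-c})$.

\textup{(a)} The variety $C_{D_1}\times\dots\times C_{D_k}$ satisfies the Tate conjecture in every codimension over every finite extension of $\FF_q$.

\textup{(b)} A given simple abelian variety over $\overline{\FF}_q$ is not an isogeny factor of $J_D$ over $\overline{\FF}_q$. In particular $J_D$ has no supersingular factor.

\textup{(c)} Every non-zero abelian subvariety of $J_D$ over $\FF_q$ has dimension at least $c\sqrt{\log n}$.
\end{corollary}

By a theorem of Kahn \cite{Kahn}, rational and numerical equivalence agree, with rational coefficients, on the products in (a).

\subsection{Comparison with the literature}
For fixed genus and $q\to\infty$, results of this kind follow from big monodromy. Chavdarov \cite{Cha} proved that the zeta numerator is usually irreducible in that limit, and Kowalski \cite{Kow} proved independence of the zeros of several curves.

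For fixed $q$, Bui and Florea \cite{BF} obtained central non-vanishing for more than $94\%$ of $D$. Ellenberg, Li and Shusterman \cite{ELS} bounded the proportion of vanishing at a fixed $s$ by a quantity that tends to zero with $q$. The papers \cite{KPS,Shen} reach 100\% at $s=\frac12$ by developing the $2$-adic method of Smith \cite{Smi}, and they are the closest to ours. Both use that $\sqrt q$ is fixed by $\alpha\mapsto q/\alpha$.

Our exponent depends on $q$, whereas theirs do not, and Shen also treats general base curves. We prove nothing about relations among several zeros of one $L$-function, and we do not prove that $J_D$ is usually simple.

\subsection{Method of proof}
We first bound $\PP(\alpha\in\cE(D))$ uniformly in $\alpha$. If $D$ has $r$ prime factors and $\alpha\in\cE(D)$, then a certain $2$-adic $r\times r$ matrix is singular. We expose its digits in blocks and show that most blocks impose a test which is passed with probability at most about $\frac12$. The tests are analysed by taking differences over cubes of primes, as in \cite{Smi}, together with repeated Cauchy--Schwarz, as in \cite{KS,KPS}. Like \cite{Shen}, we work with cocycles on a free group.

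The main difficulty occurs when $\alpha$ is $2$-adically close to $q/\alpha$. The symbol produced by differencing can then vanish identically. For $\alpha=\pm\sqrt q$, the idea of \cite{KPS} is to look one digit further, where a quartic spin symbol appears. We need an argument that works for every $\alpha$, including highly ramified ones.

For this we present the Galois group so that the product of the local relators is exactly $1$ in the free group. This is the shape of a link group \cite{Mil} and of the heuristic of Boston and Ellenberg \cite{BE}. We then deform the value $-1$ of $\chi_D$ on inertia to a variable $t$. The exact relation gives a symmetry under $t\mapsto t^{-1}$, which identifies the relevant digit with an Artin symbol of a single prime (Theorem \ref{tRefl}). The Chebotarev density theorem then suffices, and no large sieve is needed.

The uniform bound handles eigenvalues whose reduction modulo $2$ has small order. For the others, one digit of the $2$-adic logarithm is expressed through the quadratic characters of the differences of the roots of a single prime. These are analogues of the spin symbols of \cite{FIMR}. We show that enough of them are equidistributed to beat every power of $n$.

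\subsection{Layout of the paper}
Section \ref{sPre} constructs the presentation and the matrix. Section \ref{sGrid} passes to grids, and Section \ref{sRedei} bounds the corank at the first digit. Sections \ref{sRefl} and \ref{sExp} treat the later digits. Section \ref{sCS} proves the uniform bound, and Section \ref{sEnd} deduces the results above.

\section{Preliminaries}\label{sPre}
\subsection{Notation}
The odd prime power $q$ is fixed and $n$ is large. Implied constants may depend on $q$, on $k$ and on the parameter $\delta$ below, but never on $\alpha$ or $\beta$. We use the following conventions.
\begin{itemize}
\item A prime is a monic irreducible $p\in\FF_q[T]$, and $|p|=q^{\deg p}$.
\item We embed $\overline\Q\subset\mathbb C$ in $\overline\Q_2$, with valuation normalized by $v(2)=1$. A bar denotes reduction to $\overline\FF_2$.
\item For a unit $\alpha$, the order of $\bar\alpha$ is $e(\alpha)$, and $\Log\alpha$ is the $2$-adic logarithm. The kernel of $\Log$ consists of the roots of unity.
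\item Subgroups are closed, homomorphisms are continuous, and $[g,h]=ghg^{-1}h^{-1}$.
\end{itemize}
Since $J_D[2]$ is a subquotient of the permutation module on the roots of $D$,
\begin{equation}\label{eMod2}
\det(z-\mathrm{Frob}\mid J_D[2])\quad\text{divides}\quad\prod_{p\mid D}(z^{\deg p}-1)\quad\text{in }\FF_2[z].
\end{equation}

\subsection{The Galois group}
Let $S$ be the set of primes of degree at most $n$, listed by increasing degree. Consider the maximal pro-$2$ extension of $\overline\FF_q(T)$ unramified outside $S\cup\{\infty\}$. Let $\Pi$ and $G$ be its Galois groups over $\overline\FF_q(T)$ and over $\FF_q(T)$.

In a decomposition group at $\infty$, choose a generator $x_\infty$ of inertia and an arithmetic Frobenius $F$ that fixes $\sqrt T$. Then $G=\Pi\rtimes\langle F\rangle$ and $Fx_\infty F^{-1}=x_\infty^q$. The group $\Pi$ is free pro-$2$ \cite[XIII, 2.12]{SGA}. By Kummer theory, $\Pi^{\rm ab}$ has a basis of inertia generators $e_a$, indexed by the roots of the primes in $S$, such that
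\[
Fe_a=q\,e_{a^q},\qquad x_\infty=-\sum_ae_a.
\]
For $p\in S$ of degree $d$, choose a decomposition group at $p$ and an element $f_p$ of it lying in $\Pi F^d$. The group determines a root $a$ of $p$. Let $x_p$ be its inertia generator with image $q^{1-d}e_a$. Then $f_px_pf_p^{-1}=x_p^{|p|}$, and $G$ is generated by $F$ and the $x_p$.

We shall evaluate functions at $f_p$ that are not class functions, so these choices matter.

\begin{lemma}\label{lCheb}
Fix $\delta>0$. For large $n$ the choices can be made so that the following holds. Let $n^\delta\le d\le n$. Let $\Gamma$ be a quotient of $G$ of order at most $q^{d/20}$, whose ramified primes have total degree at most $2n$. Then for every $\varphi\colon\Gamma\to[-1,1]$, the mean of $\varphi(f_p)$ over the primes of degree $d$ is within $q^{-d/4}$ of the mean of $\varphi$ over the image of $\Pi F^d$.
\end{lemma}

\begin{proof}
Conjugate the choices by independent Haar random elements of $G$. The cover defined by $\Gamma$ is tame, so it has genus $O(n|\Gamma|)$. Fix $\gamma$ in the image of $\Pi F^d$. By the Chebotarev density theorem \cite[Proposition 7.4.8]{FJ}, the expected proportion of $p$ with $f_p\mapsto\gamma$ is within $O(q^{-d/3})$ of the uniform value. By Hoeffding's inequality, the proportion is within $q^{-d/3}$ of its expectation except with probability $2\exp(-q^{d/3}/d)$.

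There are at most $q^{2n+1}$ possible sets of ramified primes, and $\Gamma$ is generated by $F$ and at most $2n$ inertia generators. So there are at most $\exp(q^{d/10})$ pairs $(\Gamma,\gamma)$. A union bound over these pairs and over $d$ finishes the proof.
\end{proof}

\subsection{An exact relation}
Take the free profinite group on symbols $F$ and $\xi_p$ for $p\in S$. Let $\cF$ be its largest quotient in which the normal closure $N$ of the $\xi_p$ is pro-$2$. Map $\cF$ onto $G$ by $F\mapsto F$ and $\xi_p\mapsto x_p$. The kernel $\cR$ lies in $N$, and $N/\cR=\Pi$.

\begin{proposition}\label{pPres}
There are lifts $y_p,\xi_\infty\in\cF$ of $f_p,x_\infty$ such that the elements
\[
R_p=y_p\xi_py_p^{-1}\xi_p^{-|p|},\qquad R_\infty=F\xi_\infty F^{-1}\xi_\infty^{-q}
\]
satisfy
\begin{equation}\label{eRel}
\Big(\prod_{p\in S}R_p\Big)R_\infty=1\quad\text{in }\cF.
\end{equation}
Moreover, $\cR$ is the normal closure of the $R_p$ with $p\in S$.
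\end{proposition}

\begin{proof}
Put $\cR_0=\cR$ and $\cR_{i+1}=[\cR_i,N]$. By our normalization of the $x_p$, we can choose $\xi_\infty$ with image
\[
-\sum_p\frac{F^{\deg p}-|p|}{F-q}\,\xi_p
\]
in $N^{\rm ab}$. For any lifts $y_p$, the left side of \eqref{eRel} then lies in $\cR\cap[N,N]$. This group equals $\cR_1$, because $N\to\Pi$ splits.

Suppose that the left side lies in $\cR_{i+1}$. Replace $y_p$ by $y_p\nu_p$ and $\xi_\infty$ by $\xi_\infty\nu$, where $\nu_p\in\cR_i$ and $\nu\in\cR_{i+1}$. Its class in $\cR_{i+1}/\cR_{i+2}$ changes by
\[
\sum_pF^{\deg p}[\nu_p,\xi_p]+(F-q)\nu .
\]
These changes form a closed subgroup. It contains the image of $F-q$, so it is $F$-stable. It therefore contains the commutators of $\cR_i$ with all $F^j\xi_pF^{-j}$, and is the whole group. So we can move the left side into $\cR_{i+2}$. The process converges because $N$ is pro-$2$.

Modulo the $R_p$, the group $N^{\rm ab}$ is generated by $\sum_p\deg p$ elements, and hence so is $N$. This is the rank of its free quotient $\Pi$, which proves the last assertion.
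\end{proof}

\subsection{The matrix of a quadratic character}
Let $D=p_1\cdots p_r\in\mathcal H_n$ and $d_j=\deg p_j$. Killing the $\xi_p$ with $p\nmid D$ gives a group $\cF_r$ on generators $F,\xi_1,\dots,\xi_r$. It contains elements $y_j,\xi_\infty,R_j,R_\infty$, which depend on $D$ and satisfy \eqref{eRel}.

Let $\alpha\in\overline\Q_2$ be a unit and let $\w\in\overline\Q_2^{\,r}$. Let $\cF_r$ act on the affine line by
\begin{equation}\label{eAct}
F\cdot x=\alpha x,\qquad\xi_j\cdot x=2w_j-x.
\end{equation}
Define the matrix $M_D(\alpha)$ by $M_D(\alpha)\w=(y_j\cdot w_j-w_j)_j$. Then
\begin{equation}\label{eShape}
M_D(\alpha)=\operatorname{diag}(\pm\alpha^{d_j}-1)+2A,\qquad\bar A_{jl}=\kappa_l(y_j),
\end{equation}
with $A$ integral. Here $\kappa_l$ is the $\overline\FF_2$-valued cocycle that is $1$ on $\xi_l$ and $0$ on the other generators, where $F$ acts by $\bar\alpha$ and the $\xi_j$ act trivially. If $\bar\alpha^{d_l}=1$, then $\kappa_l$ kills every $R_p$, so it is a cocycle on $G$.

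\begin{lemma}\label{lSing}
If $\alpha\in\cE(D)$, then $M_D(\alpha)$ and $M_D(q/\alpha)$ are singular.
\end{lemma}

\begin{proof}
Since $q/\alpha\in\cE(D)$, it suffices to treat $\alpha$. Let $\lambda$ be the character of $G$ that sends $F$ to $\alpha$ and restricts on $\Pi$ to the quadratic character of $\sqrt D$. Let $\Pi_D$ be its kernel on $\Pi$.

The Tate module $T_2J_D$ is the maximal unramified abelian quotient of $\Pi_D$. The element $F$ fixes $\sqrt D$, so it acts on $T_2J_D$ as Frobenius, while $x_{p_1}$ acts as $-1$. Hence there is a non-zero unramified homomorphism $\kappa\colon\Pi_D\to\Q_2(\alpha)$ with $\kappa(ghg^{-1})=\lambda(g)\kappa(h)$. It extends to a cocycle on $G$, because $G/\Pi_D\cong\{\pm1\}\times\widehat\Z$ has no cohomology with coefficients in $\Q_2(\alpha)(\lambda)$.

We obtain an affine action of $G$ without a fixed point. Put the origin at the fixed point of $F$. The action then has the form \eqref{eAct} with $\w\ne0$. Since $f_{p_j}$ commutes with the reflection $x_{p_j}$ in this action, it fixes $w_j$.
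\end{proof}

\subsection{Heisenberg representations}
Let $V$ be a finitely generated module over a complete Noetherian local ring with finite residue field of characteristic $2$. Let $B$ be a symmetric bilinear form on $V$. Consider two affine actions of $\cF$ or $\cF_r$ on $V$, a \emph{first} action $x\mapsto\Lambda'(g)x+u'(g)$ and a \emph{second} action $x\mapsto\Lambda(g)x+u(g)$. We assume that the linear parts of each $\xi_p$ are scalars congruent to $1$, and that $B(\Lambda'(F)x,\Lambda(F)y)=qB(x,y)$. Let $\chi$ be the character with $\chi(F)=q$ and $\chi(\xi_p)=\Lambda'(\xi_p)\Lambda(\xi_p)$.

The rule
\begin{equation}\label{eHeis}
h(g_1g_2)=h(g_1)+\chi(g_1)h(g_2)+B\big(u'(g_1),\Lambda(g_1)u(g_2)\big)
\end{equation}
is part of a group law on tuples $(\chi,\Lambda',u',\Lambda,u,h)$. So any values of $h$ on the generators extend uniquely to a homomorphism, which we call a \emph{Heisenberg representation}. If $z\in N$ has trivial linear parts, then
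\begin{equation}\label{eConj}
h(gzg^{-1})=\chi(g)h(z)+B\big(u'(g),\Lambda(g)u(z)\big)-B\big(u(g),\Lambda'(g)u'(z)\big).
\end{equation}

\section{Gridding}\label{sGrid}
\begin{mydef}
Let $0<\delta\le10^{-3}$. We call $D\in\mathcal H_n$ \emph{$\delta$-admissible} if the degrees $d_1,\dots,d_r$ of its prime factors satisfy the following conditions.
\begin{enumerate}
\item[(1)] We have $r\le3\log n$, and at most $3\delta\log n$ of the $d_j$ are at most $n^\delta$.
\item[(2)] At least $\frac13\log n$ of the $d_j$ exceed $n^{1/100}$.
\item[(3)] No $d_j$ is divisible by a power of $2$ exceeding $n^\delta$.
\item[(4)] Each integer $e>n^\delta$ divides $d_j$ for at most one $j$.
\item[(5)] If an odd $e>n^\delta$ divides some $d_j$, then $2$ has order at least $(\log n)^2$ modulo $e$.
\end{enumerate}
\end{mydef}

\begin{lemma}\label{lAdm}
The probability that $D$ is not $\delta$-admissible is $O(n^{-c})$ for some $c=c(\delta)>0$.
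\end{lemma}

\begin{proof}
By \cite[Theorem 7.3]{KPS}, outside a proportion $O(n^{-c})$ the polynomial $D$ has at least $0.4\log n$ prime factors, fewer than $0.05\log n$ of which have degree at most $n^{1/100}$. This gives (2).

For the other conditions we use that $\PP(g\mid D)\le2q^{-\deg g}$ for monic $g$. If $\omega$ counts the prime factors with degree in a set $E$, it follows that
\[
\EE\,z^\omega\le2\exp\Big((z-1)\sum_{d\in E}1/d\Big)\qquad(z\ge1).
\]
Markov's inequality with $z=3$ gives (1). An integer $e$ divides one of the $d_j$ with probability $O(e^{-1}\log n)$, and two of them with probability $O(e^{-2}\log^2n)$. This gives (3) and (4).

Finally, $2^f-1$ has at most $f$ prime factors $\ell$. Hence for $f\le(\log n)^2$,
\[
\sum_{e\mid2^f-1,\ e>n^\delta}\frac1e\le n^{-\delta/4}\prod_{\ell\mid2^f-1}(1-\ell^{-3/4})^{-1}\le n^{-\delta/4}\exp\big(O(\sqrt{\log n})\big).
\]
Summing over $f$ gives (5).
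\end{proof}

A \emph{grid} is the set of $\delta$-admissible $D$ with given prime factors of degree at most $n^\delta$ and given degrees for the other prime factors. By (4) the latter degrees are distinct, so on a grid these primes are independent and uniformly distributed.

Call $\alpha$ \emph{$\delta$-small} if $e(\alpha)\le n^\delta$, and \emph{$\delta$-large} otherwise. Let $D$ be $\delta$-admissible. By \eqref{eMod2}, (1) and (3), at most $n^{2\delta}$ of its eigenvalues have any given reduction. So $D$ has at most $n^{4\delta}$ small eigenvalues, and each of them satisfies
\begin{equation}\label{eDeg}
[\Q_2^{\rm nr}(\alpha):\Q_2^{\rm nr}]\le n^{2\delta},\qquad[\Q_2(\alpha):\Q_2]\le n^{3\delta}.
\end{equation}

The next four sections prove the following theorem.

\begin{theorem}\label{tUnif}
There is $c_0>0$ such that $\PP(\alpha\in\cE(D))\ll n^{-c_0}$ uniformly in $\alpha\in\overline\Q$.
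\end{theorem}

We begin with some reductions. Put
\[
C_0=\lceil\log_2(4q^2)\rceil\ge6,\qquad L=10C_0,\qquad\delta=10^{-6}/L,
\]
and make the choices of Lemma \ref{lCheb}. We may assume that $\alpha$ is a Weil $q$-number, and we may replace it by any conjugate over $\Q$. The non-zero algebraic integer $(\alpha-1)(\alpha-q)$ has all its complex absolute values at most $4q^2$. Taking the norm shows that some conjugate has valuation at most $C_0$.

If $e(\alpha)>n^{\delta/2}$, then \eqref{eMod2} gives $\PP(\alpha\in\cE(D))\ll n^{-\delta/2}\log n$. By Lemma \ref{lAdm} and \eqref{eDeg}, it therefore suffices to work on one grid and to assume that
\begin{equation}\label{eStand}
e(\alpha)\le n^{\delta/2},\qquad[\Q_2(\alpha):\Q_2]\le n^{3\delta},\qquad v\big((\alpha-1)(\alpha-q)\big)\le C_0.
\end{equation}
Until the end of Section \ref{sCS}, probabilities refer to this grid.

\section{The R\'edei matrix}\label{sRedei}
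\begin{proposition}\label{pRedei}
With probability $1-O(1/n)$, the matrix $M_D(\alpha)$ has at most $4\delta\log n$ elementary divisors of valuation greater than $1$, counting those equal to zero. The same holds for $M_D(q/\alpha)$.
\end{proposition}

\begin{proof}
We use only the first condition in \eqref{eStand}, so it suffices to treat $\alpha$. Let $\Sigma$ be the set of $j$ with $v(\alpha^{d_j}-1)\ge1$. By \eqref{eShape}, the diagonal entries outside $\Sigma$ have valuation less than $1$. Eliminating their rows and columns changes the $\Sigma\times\Sigma$ block by entries of valuation greater than $1$. So we must bound the corank of the reduction of $\frac12M_D(\alpha)_{\Sigma\times\Sigma}$. Discarding the fixed primes of the grid costs at most $3\delta\log n$.

The off-diagonal entries of the remaining matrix are $\kappa_l(f_{p_j})$. Its $j$th diagonal entry is a function of $p_j$ plus an element $\sigma_j\in\FF_2$ that records the sign in \eqref{eShape}. At the cost of a factor $2^r$ in the probability, we replace $(\sigma_j)$ by a fixed vector.

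Let $\kappa_l'$ be the analogue of $\kappa_l$ for $\bar\alpha^{-1}$. We claim that for distinct $j,l\in\Sigma$,
\begin{equation}\label{eRec}
\kappa_j(f_{p_l})+\kappa'_l(f_{p_j})\quad\text{is constant on the grid.}
\end{equation}
Take the Heisenberg representation over $\FF_2(\bar\alpha)$ with $B(x,y)=xy$, $u'=\kappa_l'$, $u=\kappa_j$, and $h=0$ on the generators. Then $R_j$ and $R_l$ are central, with $h(R_j)=\kappa_l'(f_{p_j})$ and $h(R_l)=\kappa_j(f_{p_l})$. The relators at the other primes are trivial. So $R_\infty$ is central by \eqref{eRel}. If $\bar\alpha\ne1$, this forces $u(\xi_\infty)=u'(\xi_\infty)=0$, and then $h(R_\infty)=0$. If $\bar\alpha=1$, then $h(R_\infty)=h(\xi_\infty^{1-q})=\frac{q-1}2d_jd_l$. This proves the claim.

Now expose the primes one at a time. Each step adds a row and a column to a principal minor, say of size $i$ and corank $b$. Apply Lemma \ref{lCheb} to the group $\FF_2(\bar\alpha)^i\rtimes\langle\bar\alpha\rangle$. It shows that the new row, without its diagonal entry, is uniformly distributed in $\FF_2(\bar\alpha)^i$ up to an error $q^{-d_j/4}\le2^{-r}$. By \eqref{eRec}, the same is true of the new column.

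A subspace of codimension $b$ over $\overline\FF_2$ contains at most a proportion $2^{-b}$ of $\FF_2(\bar\alpha)^i$. If the new row and column lie outside the old row and column spaces, then the corank falls. Hence it rises with probability at most $2^{2-b}$, and it never rises by more than $1$.

Put $t=\frac12\delta\log n$. A final corank above $2t$ requires at least $t-2$ rises from values $b\ge t$. The total probability is at most $4^r2^{-(t-2)^2}\ll1/n$.
\end{proof}

\section{Reflection principles}\label{sRefl}
\subsection{The diagonal Artin pairing}
Let $\cO$ be the ring of integers of $\Q_2(\alpha)$. Put
\[
V=\cO^2,\qquad\phi=\operatorname{diag}(\alpha,q/\alpha),\qquad B_0\big((x,x'),(y,y')\big)=xy'+x'y.
\]
For $\w\in V^r$, let $\cF_r$ act on $V$ by \eqref{eAct}, with $\phi$ in place of $\alpha$. The map $\w\mapsto(y_j\cdot w_j-w_j)_j$ has matrix $\M_D=M_D(\alpha)\oplus M_D(q/\alpha)$. Extend $B_0$ to $V^r$ as an orthogonal sum, and set
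\[
\Art_D(\w)=B_0(\w,\M_D\w).
\]

Let $m$ be even with $2L\le m\le10^{-3}\log n$. We call $\w$ an \emph{$m$-solution} for $D$ if both of its components in $\cO^r$ are primitive and $\M_D\w\equiv0\bmod2^m$.

In that case $R_j$ acts as translation by $2(y_j\cdot w_j-w_j)\in2^mV$. By \eqref{eRel}, $R_\infty$ also translates by an element of $2^mV$. That element is $(\phi-1)(\xi_\infty\cdot0)$ or $(\phi-q)(\xi_\infty\cdot0)$, according as $\xi_\infty$ has linear part $-1$ or $1$. So \eqref{eStand} gives
\begin{equation}\label{eInf}
\xi_\infty\cdot0\in2^{m-C_0}V.
\end{equation}

\begin{lemma}\label{lGap}
Let $\w$ be an $m$-solution for $D$. If no elementary divisor of $\M_D$ has valuation in $(m-L,m+L)$, then $\Art_D(\w)\equiv0\bmod2^{m+2C_0}$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eLeft}
2B_0(\w,\M_D\mathbf x)\equiv0\bmod2^{m-C_0}\qquad\text{for all }\mathbf x\in V^r.
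\end{equation}
Work modulo $2^{m-C_0}$. Let $\iota(a',a)$ be the tuple with linear parts $-1$ and $(u',u,h)=(2a',2a,2B_0(a',a))$. By \eqref{eHeis} it is an involution, and $g\,\iota(a',a)g^{-1}=\iota(g\cdot a',g\cdot a)$.

Take the Heisenberg representation with first action given by $\w$, second action given by $\mathbf x$, $h(F)=0$ and $\xi_j\mapsto\iota(w_j,x_j)$. Then $R_j$ maps to $\iota(w_j,y_j\cdot x_j)\iota(w_j,x_j)$, which has $u'=0$ and $h=2B_0(w_j,y_j\cdot x_j-x_j)$. By \eqref{eInf}, $u'$ vanishes on $F$ and $\xi_\infty$. Hence $h(R_\infty)=qh(\xi_\infty)-qh(\xi_\infty)=0$. Now \eqref{eRel} gives \eqref{eLeft}.

By the hypothesis and Smith normal form, we can write $\w=\w_1+2^L\mathbf x$ with $\M_D\w_1\equiv0\bmod2^{m+L}$. Then \eqref{eLeft} shows that $\Art_D(\w)$ is divisible by $2^{m+L-C_0-1}$.
\end{proof}

\subsection{Choice of the varying primes}
Put $K=m+2$, which is even. Fix $\w\in V^r$ with both components primitive. Let $\cP$ be the set of $j$ with $d_j>n^{1/100}$. For non-empty $J\subseteq\cP$, let $W_J\subseteq V$ be the smallest $\phi$-stable $\cO$-module that contains $2^{C_0+4}V$ and the vectors
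\[
2(w_j-w_l)\quad(1\le j,l\le r),\qquad w_i-w_{i'},\quad(\phi-1)w_i\quad(i,i'\in J).
\]
Note that $2W_\cP\subseteq W_J\subseteq W_\cP$.

\begin{lemma}\label{lLat}
There are a set $I\subseteq\cP$ of size $K$, disjoint subsets $Q,Q'\subseteq I$ of size $4$, and $b\in\cO$ with $v(b)\le C_0+3$, such that
\[
B_0(W_I,W_I)=b\cO,\qquad B_0(W_Q,W_{Q'})\not\subseteq2b\cO.
\]
\end{lemma}

\begin{proof}
Any generating set of a lattice of rank $2$ over $\cO$ contains a basis. So every $J$ with $|J|\ge4$ has a subset $Q$ of size $4$ with $W_Q=W_J$. Starting from $\cP_0=\cP$, choose such a subset $Q_j$ of $\cP_j$ and put $\cP_{j+1}=\cP_j\setminus Q_j$. Then
\[
W_{\cP_0}\supseteq W_{\cP_1}\supseteq W_{\cP_2}\supseteq W_{\cP_3}\supseteq2W_{\cP_0}.
\]
Comparing determinants gives $j\le2$ and $\varpi\in\cO$ with $v(\varpi)\le\frac23$ and $\varpi W_{\cP_j}\subseteq W_{\cP_{j+1}}$. Take $Q=Q_j$ and $Q'=Q_{j+1}$, and take any $I\subseteq\cP_j$ of size $K$ containing both. Then $W_I=W_Q$. If $b$ generates $B_0(W_I,W_I)$, then $B_0(W_Q,W_{Q'})$ contains $\varpi b$.

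It remains to bound $v(b)$. The lattice $W_I$ contains $2(\phi-1)w_j$ for all $j$. Choose $j$ and $l$ so that the first coordinate of $w_j$ and the second coordinate of $w_l$ are units. Then one of $B_0(w_j,w_j)$, $B_0(w_l,w_l)$, $B_0(w_j,w_l)$ has valuation at most $1$. The map $2(\phi-1)$ multiplies $B_0$ by $4(\alpha-1)(q/\alpha-1)$, so $v(b)\le C_0+3$.
\end{proof}

Write $W=W_I$ and $B=B_0/b$. Rename the indices so that $I=\{1,\dots,K\}$, $1\in Q'$ and $K\notin Q\cup Q'$. The factors in \eqref{eRel} keep their original order, which is the same throughout the grid.

\subsection{Deforming the character}
Let $X=(X_1,\dots,X_K)$ and $Y=(Y_1,\dots,Y_K)$ be variables, and put
\[
\mathcal A=(\cO/2^{K+2})[X,Y]\big/(\text{monomials of degree }K+2).
\]
Define an affine action $x\mapsto\Lambda_X(g)x+u_X(g)$ of $\cF_r$ on $W\otimes\mathcal A$ by
\begin{align*}
F&\colon x\mapsto\phi x+(\phi-1)w_K,\\
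\xi_j&\colon x\mapsto2(w_j-w_K)-x&&(j\notin I),\\
\xi_i&\colon x\mapsto x+X_i\big(x-(w_i-w_K)\big)&&(i\in I).
\end{align*}
The substitution $X_i=-2$ for all $i$ is well defined modulo $2^{K+2}$. It recovers the action given by $\w$, with the origin moved to $w_K$.

Let $\rho$ be the Heisenberg representation for $B$ with first action $(\Lambda_Y,u_Y)$ and second action $(\Lambda_X,u_X)$, in which $h=h_{Y,X}$ is zero on the generators. Thus $\chi(\xi_i)=(1+X_i)(1+Y_i)$ for $i\in I$.

For $i\in I$, the \emph{$i$th type} $\tau_i(D)$ is the list of the values $\rho(\xi_\infty)$ and $\rho(y_j)$, for $j\ne i$, at $X_i=Y_i=0$. This specialization kills $\xi_i$, so $\tau_i(D)$ does not depend on $p_i$.

Put $X_i^*=(1+X_i)^{-1}-1$. The \emph{top coefficient} of a polynomial in $X$ will mean its coefficient of $X_1\cdots X_{K-1}$. Let $H(g)$ be the top coefficient of $h_{Y,X}(g)$ at
\begin{equation}\label{eSpec}
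Y=(0,X_2^*,\dots,X_{K-1}^*,0),\qquad X_K=0,
\end{equation}
and define $\mu(D)=H(y_K)\bmod2$, an element of $\cO/2$.

\begin{theorem}\label{tRefl}
Let $D,D'$ be points of the grid with $\tau_i(D)=\tau_i(D')$ for all $i\in I$. If $\w$ is an $m$-solution for $D$, then
\[
\Art_{D'}(\w)-\Art_D(\w)\equiv2^Kb\,\big(\mu(D')-\mu(D)\big)\bmod2^{K+1}b.
\]
\end{theorem}

\begin{proof}
Let $y_j$ and $\xi_\infty$ be the elements of $\cF_r$ attached to $D$. Write those attached to $D'$ as $y_jz_j$ and $z_\infty\xi_\infty$. Below, $j$ ranges over $1,\dots,r,\infty$.

\emph{Step 1: a linear relation.} By hypothesis, $\rho(z_j)=1$ at $X_i=Y_i=0$ for every $i\in I\setminus\{j\}$. The scalar $\Lambda_X(z_j)$ has the form $\pm\prod_i(1+X_i)^{a_i}$, so it must be $1$. Moreover $u_X(z_j)$ is divisible by $\prod_{i\in I\setminus\{j\}}X_i$.

Consider the tuples with trivial linear parts in which $u$ and $u'$ have no terms of degree below $K-1$. Since $2K-2\ge K+2$, they form an abelian normal subgroup on which $u$, $u'$ and $h$ are additive. This subgroup contains every $\rho(z_j)$. Writing it additively and comparing \eqref{eRel} for $D$ and $D'$, we obtain
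\begin{equation}\label{eCycle}
\sum_j\theta_jz_j=0,\qquad\theta_j=g_jy_j(1-\xi_j)\quad(j\ne\infty),\qquad\theta_\infty=R_\infty^{-1}F-\sum_{a=0}^{q-1}\xi_\infty^a.
\end{equation}
Here group elements act by conjugation, and $g_j$ is the product of the relators that precede $R_j$ in \eqref{eRel}.

Write $\theta_j=\sum_gn_{j,g}\,g$, and put
\[
\Phi(Y,X)=\sum_j\sum_gn_{j,g}\,B\big(u_Y(g),\Lambda_X(g)u_X(z_j)\big).
\]
By \eqref{eConj}, the $h$-coordinate of \eqref{eCycle} reads
\begin{equation}\label{eKey}
\Phi(Y,X)-\Phi(X,Y)+\sum_j\chi(\theta_j)\,h_{Y,X}(z_j)=0.
\end{equation}
We have $\Phi(Y,X)=0$ at $X_i=Y_i=0$. Indeed the terms with $j\ne i$ vanish, and the two terms with $j=i$ cancel. Since $u_Y(\xi_K)=0$ for all $Y$, the same argument shows that $\Phi(Y,X)$ is divisible by $X_K$.

\emph{Step 2: symmetry.} Put $f(X)=\Phi(X^*,X)$. By Step 1 we can write
\[
f(X)=X_1\cdots X_K\Big(f_0+\sum_if_iX_i\Big),\qquad f_0,f_i\in\cO/2^{K+2}.
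\]
At $Y=X^*$ all the $\chi(\theta_j)$ vanish, so \eqref{eKey} gives $f(X)=f(X^*)$. Since $X_i^*=-X_i+X_i^2-\cdots$ and $K$ is even, comparing terms of degree $K+1$ gives $2f_i=-f_0$. Therefore
\begin{equation}\label{eEven}
f(-2,\dots,-2)=2^K(1+K)f_0.
\end{equation}

\emph{Step 3: moving to the prime $p_K$.} In \eqref{eKey}, take $Y=(X_1^*,\dots,X_{K-1}^*,0)$ and extract the coefficient of $X_1\cdots X_K$. By the last sentence of Step 1, the first term contributes $f_0$ and the second term is zero.

For $j\ne K,\infty$ we have $\chi(\theta_j)=0$. For $j=\infty$, both $\chi(\theta_\infty)$ and $h_{Y,X}(z_\infty)$ are divisible by $X_K$, so there is no contribution. Finally $\chi(\theta_K)=-\chi(g_Ky_K)X_K$, the constant term of $\chi(g_Ky_K)$ is $|p_K|$, and $h_{Y,X}(z_K)$ is divisible by $X_1\cdots X_{K-1}$. So $f_0$ is $|p_K|$ times the top coefficient of $h_{X^*,X}(z_K)$.

\emph{Step 4: extracting a factor $2$.} Set $X_K=Y_K=0$, and let $Z=(0,X_2,\dots,X_{K-1},0)$. Thus $H$ is the top coefficient of $h_{Z^*,X}$. By \eqref{eHeis}, the function
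\[
h_{Y,X}+h_{X,Y}-B(u_Y,u_X)
\]
is a cocycle for $\chi$. At $Y=Z^*$ the character $\chi$ involves only $X_1$, and the value of the cocycle on each generator involves at most one variable. So each monomial in each value of the cocycle involves at most two variables, and the top coefficient is zero.

At $z_K$ the term $B(u_Y,u_X)$ vanishes. Hence $h_{X,Z^*}(z_K)$ has top coefficient $-H(z_K)$. The substitution $X\mapsto X^*$ multiplies top coefficients by $(-1)^{K-1}=-1$, so $h_{X^*,Z}(z_K)$ has top coefficient $H(z_K)$. The part of $h_{X^*,X}$ that is linear in $X_1$ is the sum of the corresponding parts of $h_{Z^*,X}$ and $h_{X^*,Z}$. Thus $f_0=2|p_K|H(z_K)$, and \eqref{eEven} becomes
\begin{equation}\label{eOne}
f(-2,\dots,-2)\equiv2^{K+1}H(z_K)\bmod2^{K+2}.
\end{equation}

\emph{Step 5: the left side of \eqref{eOne}.} Return to the action on $V$ given by $\w$. By Step 1, each $z_j$ acts as a translation by some $t_j\in2^{K-1}W$. The computation leading to \eqref{eCycle} applies to these translations and gives $\sum n_{j,g}\Lambda(g)t_j=0$. Since $(-2)^*=-2$,
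\[
f(-2,\dots,-2)\equiv\sum_{j,g}n_{j,g}\,B\big(g\cdot0+\Lambda(g)w_K-w_K,\ \Lambda(g)t_j\big)\bmod2^{K+2}.
\]
The term $-w_K$ contributes zero, by the relation just noted. The term $\Lambda(g)w_K$ contributes $\sum_j\chi(\theta_j)B(w_K,t_j)=0$.

Changing $g\cdot0$ by an element of $2^{m-C_0}V$ does not affect the sum modulo $2^{K+2}$, because $m-C_0-v(b)\ge3$. By \eqref{eInf} we may therefore drop $j=\infty$. We may also drop the factors $g_j$. For $j\ne\infty$ what remains is
\[
B\big(y_j\cdot0+y_j\xi_j\cdot0,\ \Lambda(y_j)t_j\big)=2B\big(y_j\cdot w_j,\Lambda(y_j)t_j\big)\equiv2B\big(w_j,\ y_jz_j\cdot w_j-y_j\cdot w_j\big).
\]
So the left side of \eqref{eOne} is congruent to $2b^{-1}(\Art_{D'}(\w)-\Art_D(\w))$.

\emph{Step 6: the right side of \eqref{eOne}.} Apply \eqref{eHeis} to $y_Kz_K$ at the specialization \eqref{eSpec}. There both $h(z_K)$ and $u_X(z_K)$ are divisible by $X_1\cdots X_{K-1}$. So only the constant terms of $\chi(y_K)$ and $u_Y(y_K)$ affect the top coefficient. The first is odd. The second is congruent modulo $2W$ to $y_K\cdot w_K-w_K$, which lies in $2^mV\subseteq2W$. Hence $\mu(D')-\mu(D)\equiv H(z_K)\bmod2$.
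\end{proof}

\section{Expansion maps}\label{sExp}
We keep the notation of Section \ref{sRefl}. We now show that the sum of $\mu$ over a suitable cube is a non-trivial Artin symbol of $p_K$. The construction is a variant of the expansion maps of \cite{Smi,KPS}.

For $J\in\{Q,Q'\}$, let $U_J$ be the $\phi$-stable additive group generated by
\[
w_i-w_{i'},\qquad(\phi-1)w_i,\qquad2(w_j-w_i)\qquad(i,i'\in J,\ j\notin I).
\]
Then $W_J\subseteq\cO U_J+2W+2^{C_0+4}V$, and $B$ pairs the last two summands with $W$ into $2\cO$. By Lemma \ref{lLat}, there are $a\in U_Q$ and $a'\in U_{Q'}$ with $B(a,a')\notin2\cO$. Fix an additive character $\psi\colon\cO/2\to\{\pm1\}$ with $\psi(B(a,a'))=-1$.

\begin{proposition}\label{pExp}
Fix the primes $p_j$ with $j\notin I$. For $1\le i<K$, let $p_i^0\ne p_i^1$ be primes of degree $d_i$. Suppose that there is a point $D$ of the grid, with $\w$ as an $m$-solution, such that $\tau_K$ takes the value $\tau_K(D)$ at every vertex $p^\omega=(p_i^{\omega_i})_{i<K}$, $\omega\in\{0,1\}^{K-1}$. Then
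\[
\Big|\EE_{p_K}\,\psi\Big(\sum_\omega\mu(p^\omega,p_K)\Big)\Big|\le q^{-d_K/4}.
\]
\end{proposition}

\begin{proof}
Specialize $\rho$ by \eqref{eSpec}, and reduce modulo $2$ and all $X_i^2$. Call the result $\bar\rho$. In this ring $X_i^*=X_i$, so the first action is the second action with $X_1=0$. Write $X_J=\prod_{i\in J}X_i$.

Define a homomorphism $\tilde\rho$ on $\cF$ as follows. It sends $F$ to $\bar\rho(F)$, and $\xi_{p_j}$ to $\bar\rho(\xi_j)$ for $j\notin I$. It sends both $\xi_{p_i^0}$ and $\xi_{p_i^1}$ to $\bar\rho(\xi_i)$, and it kills all other $\xi_p$.

The coefficient of $X_J$ in $\tilde\rho(g)$ is the sum, over the $2^{|J|}$ choices of $(\omega_i)_{i\in J}$, of the coefficient of $X_J$ in $\bar\rho(g)$ computed at a vertex with these choices. To see this, give $p_i^0$ and $p_i^1$ separate variables and then identify them. A monomial that survives uses at most one variable from each pair. In particular, if $\tilde H(g)$ denotes the top coefficient of the $h$-coordinate of $\tilde\rho(g)$, then
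\[
\sum_\omega\mu(p^\omega,p_K)=\tilde H(y_{p_K}).
\]

We claim that $\tilde H$ descends to $G$. Let $j\notin I$. Since $\bar\rho(y_j)$ is the same at all vertices, $\tilde\rho(y_{p_j})$ equals its constant term. So $\tilde\rho(R_{p_j})$ is constant. The actions at $X=0$ and $X=-2$ agree modulo $2W$, and $\w$ is an $m$-solution for $D$. Hence the affine parts of $\tilde\rho(R_{p_j})$ are trivial.

Next let $p\in\{p_i^0,p_i^1\}$. In the same way, $\tilde\rho(y_p)$ is congruent modulo $X_i$ to a constant, which fixes the centre $w_i-w_K$ of $\xi_p$. Since $\tilde\rho(\xi_p)\equiv1\bmod X_i$ and $X_i^2=0$, the element $\tilde\rho(R_p)$ involves only $X_i$ and has trivial affine parts.

The character $\chi$ involves only $X_1$. By Proposition \ref{pPres} and \eqref{eConj}, every element of $\tilde\rho(\cR)$ therefore has trivial affine parts and an $h$-coordinate of degree at most $2$. Multiplication by such an element does not change $\tilde H$. So $\tilde H$ is a function on the quotient $\Gamma=\tilde\rho(\cF)/\tilde\rho(\cR)$ of $G$, as claimed.

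We now show that $\psi\circ\tilde H$ has mean zero on each coset of the image of $\Pi$. Take two homotheties with ratios $1+X_i$ and $1+X_{i'}$, and centres $x$ and $x'$. Their commutator is translation by $X_iX_{i'}(x-x')$. Apply this to $\xi_{i'}$ and each of $\xi_i$, $F\xi_iF^{-1}$ and $\xi_j\xi_i\xi_j^{-1}$, where $i\ne i'$ and $j\notin I$. We obtain the translations by $X_iX_{i'}$ times
\[
w_i-w_{i'},\qquad\phi w_i-w_{i'},\qquad2w_j-w_i-w_{i'}.
\]
A further commutator with $\xi_l$ multiplies a translation by $X_l$, and conjugation by $F$ applies $\phi$.

Put $J=\{1,\dots,K-1\}\setminus Q$, which contains $Q'$. We conclude that there are $g,g'\in N$ which act, in the second action, as the translations by $X_Qa$ and $X_Ja'$. Since $1\in J$, in the first action $g$ is the same translation and $g'$ is trivial. By \eqref{eConj}, the commutator $[g,g']$ has trivial affine parts and $\tilde H([g,g'])=B(a,a')$. Left multiplication by $[g,g']$ therefore changes the sign of $\psi\circ\tilde H$.

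Finally $\log|\Gamma|\ll2^K[\Q_2(\alpha):\Q_2]=o(d_K)$, and the ramified primes have total degree at most $2n$. Lemma \ref{lCheb} completes the proof.
\end{proof}

\section{Repeated Cauchy--Schwarz}\label{sCS}
Let $m$ be as in Section \ref{sRefl}. Partition the grid into \emph{$m$-cells} according to $\M_D\bmod2^m$. For each cell that has an $m$-solution, choose one. Let $\cB_m$ be the set of $D$ in these cells for which the chosen solution $\w$ satisfies $\Art_D(\w)\equiv0\bmod2^{m+2C_0}$.

\begin{proposition}\label{pHalf}
If $\mathcal U$ is a union of $m$-cells, then $\PP(\mathcal U\cap\cB_m)\le\frac12\PP(\mathcal U)+O(1/n)$.
\end{proposition}

\begin{proof}
Fix a cell with chosen solution $\w$. This determines $I$, $\tau_i$, $\mu$ and $\psi$. We condition on the primes $p_j$ with $j\notin I$.

For the moment, let every $\xi_l$ act as a homothety with ratio $1+Z_l$ instead of $-1$. The entries of the $j$th row of $M_D(\alpha)$ or $M_D(q/\alpha)$ become power series over $\cO$ in $Z_1,\dots,Z_r$. The coefficient of a monomial depends only on $p_j$ and on the primes whose variables occur in it. At $Z_l=-2$, only monomials of degree less than $m$ matter modulo $2^m$, and each of these involves at most $m<K$ primes. Hence
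\[
\M_D\equiv\sum_{i\in I}\M^{(i)}_D\bmod2^m,
\]
where $\M_D^{(i)}$ is a matrix over $\cO/2^m$ that does not depend on $p_i$.

Divide the cell into \emph{subcells} by fixing $\tau_i(D)$ and $\M_D^{(i)}$ for all $i\in I$. The ring $\mathcal A$ has rank $O(8^K)$ over $\cO/2^{K+2}$. By \eqref{eStand}, the number of cells and the number of subcells in a cell are therefore at most $\exp(n^{0.006})$.

The indicator function of a non-empty subcell is a product $\prod_{i\in I}\varphi_i$, where $\varphi_i$ takes values in $\{0,1\}$ and does not depend on $p_i$. Apply Cauchy--Schwarz once for each $i<K$, removing $\varphi_i$ and doubling the variable $p_i$. This gives
\[
\Big|\EE\,\psi(\mu)\prod_{i\in I}\varphi_i\Big|^{2^{K-1}}\le\EE_{p^0,p^1}\Big[\prod_\omega\varphi_K(p^\omega)\cdot\EE_{p_K}\psi\Big(\sum_\omega\mu(p^\omega,p_K)\Big)\Big].
\]
Proposition \ref{pExp} applies to every contributing cube with $p_i^0\ne p_i^1$ for all $i$. All the degrees involved exceed $n^{0.01}$, so the right side is at most $\exp(-n^{0.01}/5)$, including the degenerate cubes. Since $2^K\ll n^{0.0007}$,
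\[
\Big|\EE\,\psi(\mu)\prod_{i\in I}\varphi_i\Big|\le\exp(-n^{0.009}).
\]

Now $2^{K+1}b$ divides $2^{m+2C_0}$. So Theorem \ref{tRefl} shows that $\mu$ is constant on the intersection of the subcell with $\cB_m$. The probability of this intersection is therefore at most half that of the subcell, plus $\exp(-n^{0.009})$. Sum over the subcells, average over the primes outside $I$, and sum over the cells in $\mathcal U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tUnif}]
Put $t=\lfloor10^{-3}\log n/(2L)\rfloor$, and consider the levels $m=2L,4L,\dots,2tL$. Each $\cB_m$ is a union of $(m+2L)$-cells. So Proposition \ref{pHalf} gives, for every set $\mathcal M$ of levels,
\[
\PP\Big(\bigcap_{m\in\mathcal M}\cB_m\Big)\le2^{-|\mathcal M|}+O(1/n).
\]

Suppose that $\alpha\in\cE(D)$ and that $D$ is not an exception to Proposition \ref{pRedei}. By Lemma \ref{lSing}, $D$ has an $m$-solution for every $m$. The intervals $(m-L,m+L)$ are disjoint and lie above $1$. At most $8\delta\log n\le t/10$ of them contain the valuation of an elementary divisor of $\M_D$. By Lemma \ref{lGap}, $D$ lies in $\cB_m$ for at least $0.9t$ levels.

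There are at most $2^{t/2}$ sets of $\lceil0.9t\rceil$ levels. Hence
\[
\PP(\alpha\in\cE(D))\ll2^{-0.4t}+2^{t/2}/n,
\]
which is at most a constant times a negative power of $n$.
\end{proof}

\section{Roots of unity and several curves}\label{sEnd}
From now on probabilities refer to $\mathcal H_n$, and $\delta$ is again an arbitrary fixed number in $(0,10^{-3}]$.

\subsection{Large eigenvalues}
\begin{proposition}\label{pLarge}
Let $\ell\in\overline\Q_2$. The probability that $D$ is $\delta$-admissible and has a $\delta$-large eigenvalue $\alpha$ with $\Log\alpha=\ell$ is $O(2^{-(\log n)^2/5})$, uniformly in $\ell$.
\end{proposition}

\begin{proof}
Put $\zeta=\bar\alpha$. By \eqref{eMod2} and admissibility, exactly one prime $p=p_j$ dividing $D$ has degree $d$ with $\zeta^d=1$. There are at most $n^2$ pairs $(d,\zeta)$, and we fix one.

All diagonal entries of $M_D(\alpha)$ except the $j$th are units, and the off-diagonal entries are divisible by $2$. Since the matrix is singular, its $j$th diagonal entry is divisible by $4$. By \eqref{eShape} we get $\pm\alpha^d=1+2x$, with $x$ integral and $\bar x=\kappa_j(f_p)$. Therefore
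\[
2d\ell=\Log\big(1+4(x+x^2)\big)\equiv4(x+x^2)\bmod8 .
\]
This leaves at most two possible values for $\kappa_j(f_p)$.

Let $a$ be the chosen root of $p$, and let $\eta$ be the quadratic character of $\FF_{q^d}$. Write $f_pF^{-d}\equiv\sum_{0\le i<d}\epsilon_ie_{a^{q^i}}$ modulo $2$ and the basis vectors at other primes. Then $\kappa_j(f_p)=\sum_i\epsilon_i\zeta^i$. The element $F^d$ fixes each $\sqrt{T-a^{q^i}}$, so Kummer theory gives
\[
(-1)^{\epsilon_i}=\eta(a-a^{q^i})\qquad(0<i<d).
\]
In particular $(-1)^{\epsilon_i+\epsilon_{d-i}}=\eta(-1)$. The terms with $i=0$ and $i=d/2$ lie in $\FF_2$. Hence the sum
\begin{equation}\label{eSpin}
\sum_{0<i<d/2}\epsilon_i(\zeta^i+\zeta^{-i})
\end{equation}
takes one of at most four values, which are determined by $d$, $\zeta$ and $\ell$. Fix one of them.

Let $f$ be the degree of $\zeta+\zeta^{-1}$ over $\FF_2$. By admissibility, $\frac12(\log n)^2\le f<d/2$. The element $\zeta^i+\zeta^{-i}$ is a monic polynomial of degree $i$ in $\zeta+\zeta^{-1}$. So \eqref{eSpin} is a linear function of $(\epsilon_i)$ of rank at least $f-1$. Put $t=\lfloor(f-1)/2\rfloor$. The value of \eqref{eSpin} then determines the values of a $t$-dimensional space of linear forms that involve only the $\epsilon_i$ with $i<d/2-t$.

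Detect these $t$ conditions by characters. A non-zero form with support $E$ leads to the sum
\[
\sum_{a\in\FF_{q^d}}\eta\Big(\prod_{i\in E}(a-a^{q^i})\Big).
\]
The polynomial here has degree at most $2q^{d/2-t}$. It has a simple root at each generator of $\FF_{q^{\max E}}$. By Weil's bound, the sum has absolute value at most $2q^{d-t}$. The elements of proper subfields contribute $O(q^{d/2})$. Thus there are $O(2^{-t}q^d)$ possible primes $p$, and each divides $D$ with probability at most $2q^{-d}$. Since $t\ge\frac14(\log n)^2-1$, summing over $(d,\zeta)$ proves the proposition.
\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{tMain}]
We first show that for some $c_1>0$,
\begin{equation}\label{eLog}
\PP\big(\ell\in\Log\cE(D)\big)\ll n^{-c_1}\qquad\text{uniformly in }\ell\in\overline\Q_2.
\end{equation}
Take $\delta=\min(10^{-3},c_0/12)$. By Lemma \ref{lAdm} and Proposition \ref{pLarge}, we need only consider the numbers $\alpha$ with $\Log\alpha=\ell$ that occur as small eigenvalues of admissible polynomials. They have at most $n^{2\delta}$ reductions. Two with the same reduction differ by a root of unity of $2$-power order. By \eqref{eDeg}, this root of unity has degree at most $n^{4\delta}$ over $\Q_2^{\rm nr}$. So there are at most $2n^{6\delta}$ such numbers, and Theorem \ref{tUnif} gives \eqref{eLog}.

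Now let $k$ be arbitrary, and assume that $n:=n_1$ is the largest of the $n_i$. We may assume that $\beta$ is algebraic and a $2$-adic unit, since otherwise the event is empty. The relation then says that
\begin{equation}\label{eLin}
\sum_im_i\Log\alpha_i=\Log\beta.
\end{equation}
This time take $\delta=\min(10^{-3},c_1/(8k))$. Call an index $i$ \emph{long} if $n_i>n^\delta$. By Lemma \ref{lAdm}, we may assume that $D_i$ is $\delta$-admissible for every long $i$. Admissibility and smallness for $D_i$ are taken with respect to $n_i$.

Suppose first that $\alpha_i$ is large for some long $i$. Given the other polynomials, \eqref{eLin} leaves at most $n^{k-1}$ values for $\Log\alpha_i$. By Proposition \ref{pLarge}, this case has probability $O(n^k2^{-(\delta\log n)^2/5})$.

Otherwise, given $D_2,\dots,D_k$, each of $\alpha_2,\dots,\alpha_k$ has at most $n^{4\delta}$ possible values. So $\Log\alpha_1$ has at most $n^{4k\delta}\le n^{c_1/2}$ possible values. By \eqref{eLog}, this case has probability $O(n^{-c_1/2})$.
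\end{proof}

\begin{proof}[Proof of Corollary \ref{cAn}]
Let $D_0$ be the monic multiple of $D$ by a constant. If $L(s,\chi_D)=0$ and $\operatorname{Re}(s)=\frac12$, then one of $\pm q^s$ lies in $\cE(D_0)$. For (a), apply Theorem \ref{tMain} with $k=m_1=1$ and $\beta=q^s$. For (b), take $k=2$, $(m_1,m_2)=(1,-1)$ and $\beta=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cGeom}]
(a) Consider a K\"unneth summand of even degree, and let $E$ be the set of $i$ for which it has the factor $H^1(C_{D_i})$. If $E$ is empty, the summand is spanned by a product of point classes. Otherwise it contains a non-zero Tate class over a finite extension only if $q^{-|E|/2}\prod_{i\in E}\alpha_i$ is a root of unity for some $\alpha_i\in\cE(D_i)$. Apply Theorem \ref{tMain} to each non-empty $E$.

(b) Choose a model of the abelian variety over some $\FF_{q^j}$, and let $\beta^j$ be one of its Frobenius eigenvalues. If it is an isogeny factor of $J_D$ over $\overline\FF_q$, then $\alpha/\beta$ is a root of unity for some $\alpha\in\cE(D)$. The supersingular case is $\beta=\sqrt q$.

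(c) There are at most $\exp(O(g^2))$ monic integer polynomials of degree at most $2g$ whose roots all have absolute value $\sqrt q$. Take $g=c\sqrt{\log n}$ with $c$ small, and apply Theorem \ref{tUnif} to one root of each.
\end{proof}

\end{document}
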